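\documentclass[10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}

\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\IIone}{$\mathrm{II}_1$}
\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\begin{document}

\title[Rieffel deformation and opposite factors]{Rieffel deformation of tensor products and \IIone{} factors not elementarily equivalent to their opposites}
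\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rieffel deformation, braiding, ultrapower, elementary equivalence, opposite algebra}
\subjclass[2020]{Primary: 46L36, 03C66, Secondary: 46L65, 46M07}

\begin{abstract}
We apply Rieffel deformation to an infinite tensor product of group factors and show that the resulting braiding can be read off from any ultrapower. This gives separable \IIone{} factors which are not elementarily equivalent to their opposite algebras, hence not to any group factor. We construct continuum many pairwise inequivalent examples which are McDuff and continuum many which are full. Simple separable exact $\C^*$-algebras with the same property are also obtained.
\end{abstract}

\maketitle

\section{Introduction}
A group von Neumann algebra is isomorphic to its opposite, by inversion in the group. The same is true of group measure space factors and of matrix algebras. A.~Connes discovered that there are factors without this symmetry, first of type III \cite{Co1} and then of type \IIone{} \cite{Co2}. The second result uses his invariant $\chi(P)$, on which V.~Jones later defined a quadratic form $\kappa$ \cite{Jo}. For the interpretation of $\kappa$ as a braiding see \cite{CJP}.

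Two \IIone{} factors are elementarily equivalent, $P\equiv Q$, if they have the same first order theory or, equivalently, if they have isomorphic ultrapowers \cite{FHS}. This relation is much coarser than isomorphism, since each class contains continuum many separable factors \cite{FHS}. In this paper we consider the question whether
\[P\equiv P^{\op}\quad\text{for every \IIone{} factor }P.\]
The question is tied to the work of I.~Goldbring and T.~Sinclair \cite{GS}, who describe elementary equivalence by the metric geometry of the unitary group. That geometry is common to $P$ and $P^\op$, so it can determine the theory of every factor only if the answer is positive. Connes' theorem does not decide the matter, because $\chi(P)$ is defined by quantifying over automorphisms.

Many factors are now known to be inequivalent. R.~Boutonnet, I.~Chifan and A.~Ioana found continuum many theories among McDuff's group factors \cite{BCI}. Theories of full factors were separated in \cite{CIKE} and by J.~Peterson \cite{Pe}. Matrix ultraproducts have continuum many theories, and they need not be equivalent to their amplifications \cite{AT,AG}. As far as we know, no factor has been separated from its opposite.

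We show that the answer is negative. For every $\eps\in\{1,-1\}^\NN$ we construct a McDuff factor $M_\eps$ and a full factor $N_\eps$, both separable and embeddable in an ultrapower of the hyperfinite factor $R$, such that
\[M_\eps^\op\cong M_{-\eps},\qquad N_\eps^\op\cong N_{-\eps},\qquad
M_\eps\equiv M_\delta\iff N_\eps\equiv N_\delta\iff\eps=\delta .\]
In particular these factors are not elementarily equivalent to any group factor or group measure space factor, nor to an ultraproduct of such.

The construction rests on an idea of P.~Kasprzak \cite{Ka2}. Rieffel deformation \cite{Ri,Ka1} is an invertible functor, so it carries the tensor product to a new product, $P^\Psi\otimes_\Psi Q^\Psi=(P\otimes Q)^\Psi$, whose legs commute only up to a braiding (for related products see \cite{Majid,MRW}). In Section \ref{def} we choose a cocycle $\Psi$ which leaves certain group factors $P_1,P_2,\dots$ unchanged and deforms only their product, and we put
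\[M_\eps=P_1\otimes_\Psi P_2\otimes_\Psi P_3\otimes_\Psi\cdots .\]
If $u$ and $v$ have the same degree $k$, and $v$ lies in a later leg than $u$, then $vu=\beta(k,k)uv$ for a bicharacter $\beta$. The order of the legs can be expressed by the order of quantifiers, which leads to the invariant of Section \ref{inv}, a first order substitute for Jones' $\kappa$. We compute it in Section \ref{comp}. The asymmetry finally comes from the fact that $-1$ is not a square modulo a prime $p\equiv3\pmod 4$. Relative commutants are controlled by the diagonal spectral gap argument of \cite{McD1,BCI}.

In Section \ref{full} we pass to full factors. There we play property (T) against a deformation of a free product, as in Popa's deformation/rigidity theory \cite{IPP}. Methods of this kind were brought to elementary equivalence in \cite{Pe}, but our proof does not use the results of that paper. In the last section we obtain simple separable exact $\C^*$-algebras not elementarily equivalent to their opposites. Non-isomorphism for algebras of this type is due to N.C.~Phillips and M.G.~Viola \cite{PV}.

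We use the following notation. We write $\NN=\{1,2,\dots\}$, traces are denoted by $\tau$, and $\|x\|_2=\tau(x^*x)^{1/2}$. For a subset $X$ of an algebra $\cP$, the symbol $X'$ stands for the commutant of $X\cup X^*$ \emph{in $\cP$}, and $X''=(X')'$.

\section{Ultrapowers and the sets $K_d$}\label{inv}
By the Keisler--Shelah theorem, $P\equiv Q$ if and only if $P^\omega\cong Q^{\omega'}$ for some ultrafilters $\omega,\omega'$, see \cite[Section 2]{FHS}. An iterated ultrapower is an ultrapower. Taking a further ultrapower along a free ultrafilter on $\NN$, we may therefore assume that all our ultrafilters are countably incomplete. For an ultrafilter $\omega$ on a set $S$ this means that there are numbers $r_s>0$ with $\lim_\omega r_s=0$.

An \emph{index} is a family $n=(n_s)_{s\in S}$ of positive integers. Inequalities between indices, and intervals bounded by them, are understood pointwise. Let $Q_1\subset Q_2\subset\cdots$ be von Neumann subalgebras generating $P$. Approximating the $s$-th entries up to $r_s$, we see that every finite subset of $P^\omega$ lies in $\prod_\omega Q_{n_s}$ for some index $n$, and then for all larger ones. This will be used repeatedly.

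\begin{definition}\label{Kd}
Let $\cP$ be a \IIone{} factor and $d\in\NN$. We define $K_d(\cP)$ to be the set of those $\kappa\in\TT$ for which there is a finite set $X_0\subset\cP$ with the following property. For every finite $X\subset\cP$ there is a unitary $u\in\cP$ such that for every finite $Y\subset X_0'$ there is a unitary $v\in\cP$ satisfying
\begin{equation}\label{rel}
v\in Y',\qquad v^*u\in X',\qquad v^d=u^d,\qquad vu=\kappa uv .
\end{equation}
\end{definition}

Isomorphic factors have the same sets $K_d$. To prove that $P\not\equiv Q$ it is thus enough to find $d$ such that $K_d(P^\omega)\neq K_d(Q^{\omega'})$ for all $\omega,\omega'$.

\section{Rieffel deformation of an infinite tensor product}\label{def}
Let a compact abelian group $\Gamma$ act on a tracial von Neumann algebra $P$ preserving the trace, and let $\Psi$ be a bicharacter on $\widehat\Gamma$. For $x\in P$ in the spectral subspace of $\mathbf k\in\widehat\Gamma$, and $\xi\in L^2(P)$ in that of $\mathbf l$, put $x^\Psi\xi=\Psi(\mathbf k,\mathbf l)x\xi$. The operators $x^\Psi$ generate a tracial von Neumann algebra $P^\Psi$. Up to the convention for $\Psi$, this is the deformation of \cite{Ka1} represented on $L^2(P)$. Following \cite{Ka2} we write $P^\Psi\otimes_\Psi Q^\Psi=(P\vt Q)^\Psi$. We shall only deform group algebras graded by a homomorphism into $\widehat\Gamma$, and then $P^\Psi$ is a twisted group algebra.

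Let $p_1<p_2<\cdots$ be the primes congruent to $3$ modulo $4$. For $0\le m<n\le\infty$ let $A_{m,n}$ be the direct sum of the groups $\ZZ/p_j$ over $j\in\NN$ with $m<j\le n$. We put $A_n=A_{0,n}$ and $A=A_{0,\infty}$. A sequence $\eps\in\{1,-1\}^\NN$ defines a symmetric bicharacter on $A$,
\[\beta(k,l)=\prod_j\exp\left(2\pi i\,\eps_jk_jl_j/p_j\right).\]
It is non-degenerate on each $A_{m,n}$, and different summands $\ZZ/p_j$ are orthogonal.

Fix a torsion free cocompact lattice $G$ in $Sp(2,1)$. It has property (T) \cite{BHV}, and it is residually finite, being finitely generated and linear. It is also non-elementary hyperbolic. Hence the centralizers of its non-trivial elements are cyclic, and it contains a free group $\FF_4=\langle a,b,\tilde a,\tilde b\rangle$ \cite{BH}. Put $\FF_2=\langle a,b\rangle$ and
\[G_i=G*A_i,\qquad P_i=L(G_i),\qquad \Lambda=\bigoplus_{i\in\NN}G_i .\]
Let $\Lambda^+\supset\Lambda$ be the group of those sequences in $\prod_iG_i$ which are eventually equal to a fixed element of $\FF_2$. The retractions $G_i\to A_i$ killing $G$ give a homomorphism $\deg:\Lambda^+\to\widehat\Gamma$, where $\widehat\Gamma=\bigoplus_iA_i$. On $\widehat\Gamma$ we take the bicharacter
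\[\Psi(\mathbf k,\mathbf l)=\prod_{i>j}\beta(\mathbf k_i,\mathbf l_j).\]

\begin{definition}
We put $M_\eps=L(\Lambda)^\Psi$ and $N_\eps=L(\Lambda^+)^\Psi$. When $\eps$ is fixed we write $M$ and $N$.
\end{definition}

The cocycle $\Psi$ is trivial on each summand $A_i$ of $\widehat\Gamma$. Hence $P_i^\Psi=P_i$, and $M$ is the $\otimes_\Psi$-product of the undeformed algebras $P_i$. Concretely, $N$ is generated by unitaries $e_g$, $g\in\Lambda^+$, which form an orthonormal basis of $L^2(N)$ and satisfy
\[e_ge_h=\Psi(\deg g,\deg h)\,e_{gh}.\]
The subalgebra $M$ is generated by the $e_g$ with $g\in\Lambda$. Changing $\eps$ to $-\eps$ conjugates $\Psi$, so $e_g\mapsto e_g$ extends to a conjugate linear isomorphism $N_\eps\to N_{-\eps}$. Composing it with the adjoint we get
\begin{equation}\label{opp}
M_\eps^\op\cong M_{-\eps},\qquad N_\eps^\op\cong N_{-\eps}.
\end{equation}

\begin{remark}\label{emb}
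The map $e_g\mapsto g\otimes\deg g$ is a trace preserving embedding of $N$ into $L(\Lambda^+)\vt L(\widehat\Gamma)^\Psi$. The group $\Lambda^+$ is countable and residually finite, and $\widehat\Gamma$ is locally finite. Therefore $M$ and $N$ are separable and embed in an ultrapower of $R$.
\end{remark}

For $J\subset\NN$ let $N_J$ be generated by those $e_g$ for which $g$ is supported in $J$. Let $E_J$ be the trace preserving expectation onto $N_J$, and $M_J=M\cap N_J$. We abbreviate $M_{[1,n]}$ to $M_{\le n}$, and so on. Note that $M_J=N_J$ for finite $J$, that $E_J(M)=M_J$ and that $E_IE_J=E_{I\cap J}$. If $I\cap J=\emptyset$, then multiplication maps pairs of basis vectors to distinct basis vectors, up to phases. As in the undeformed case, it therefore gives a unitary
\begin{equation}\label{hilb}
L^2(M_I)\otimes L^2(M_J)\cong L^2(M_{I\cup J}).
\end{equation}

Let $|g|\in A$ be the sum of the coordinates of $\deg g$. We say that $x\in N$ \emph{has degrees in} $C\subset A$ if its expansion involves only the $e_g$ with $|g|\in C$. If $C$ is a coset of a subgroup, then taking the part of $x$ with degrees in $C$ does not increase the operator norm. Indeed, this map is an average of unimodular multiples of the automorphisms $e_g\mapsto\chi(|g|)e_g$, $\chi\in\widehat A$. For $k\in A$ let $\gamma_k$ be the automorphism $e_g\mapsto\beta(k,|g|)e_g$. Elements of $M_{\le n}$ have degrees in $A_n$, so the definition of $\Psi$ gives the braiding relation
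\begin{equation}\label{braid}
yx=\gamma_k(x)\,y\qquad\text{for }x\in M_{\le n}\text{ and }y\in N_{>n}\text{ with degrees in }k+A_{n,\infty}.
\end{equation}

\subsection{Relative commutants}
For $g\in G$ and finite $J$, we denote by $g_J$ the basis unitary of the sequence equal to $g$ on $J$ and trivial elsewhere. If $g\in\FF_2$ we also allow cofinite $J$. The unitary $g_J$ commutes with $N_{J^c}$.

\begin{proposition}\label{gap}
Let $J\subset\NN$ be finite or cofinite. Then for every $x\in N$
\[\|x-E_{J^c}(x)\|_2^2\le2\|[x,a_J]\|_2^2+2\|[x,b_J]\|_2^2 .\]
In particular $N$ is a full \IIone{} factor and $M$ is a McDuff \IIone{} factor.
\end{proposition}
\begin{proof}
Conjugation by $a_J$ and $b_J$ permutes the basis $(e_g)$ without phases, because $\deg$ vanishes on the corresponding sequences. The centralizer in $G$ of a non-trivial element of $G*A_i$ is cyclic if the element lies in $G$, and trivial otherwise. So $\FF_2$ permutes the basis of $L^2(N)\ominus L^2(N_{J^c})$ with amenable stabilizers, and this representation is weakly contained in the regular one. By \cite{Ke} the operator $a+a^{-1}+b+b^{-1}$ has norm at most $2\sqrt3$ in it. Since $4-2\sqrt3>\frac12$, the inequality follows.

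The case $J=\NN$ shows that $N$ is a full factor. A central element of $M$ belongs to $\bigcap_nM_{>n}=\CC$. Finally, $(a_{\{n\}})_n$ and $(b_{\{n\}})_n$ are central sequences of $M$ which do not asymptotically commute, so $M\cong M\vt R$ by \cite{McD2}.
\end{proof}

Put $\cM=M^\omega$ and $\cN=N^\omega$. For a family of sets $J=(J_s)$ we write $\cM_J=\prod_\omega M_{J_s}$, $\cN_J=\prod_\omega N_{J_s}$ and $a_J=(a_{J_s})_s$. Other symbols carrying an index are read in the same way. We have $\cN_I\cap\cN_J=\cN_{I\cap J}$, and likewise for $\cM$. The constant in Proposition \ref{gap} does not depend on $J$, so
\begin{equation}\label{comm}
\{a_J,b_J\}'=\cN_{J^c}\ \text{ in }\cN,\qquad \{a_J,b_J\}'=\cM_{J^c}\ \text{ in }\cM .
\end{equation}
In the second formula the sets $J_s$ are finite.

We also need to control degrees by a single unitary. For $l\in A_n\subset G_n$ let $t_n(l)$ be the corresponding unitary of the $n$-th leg. All elements of $A$ have odd order, so we may put $q(l)=\beta(l,l/2)$. Then $q(k+l)=q(k)q(l)\beta(k,l)$. For integers $0\le m<n$ define
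\[w_{m,n}=|A_{m,n}|^{-1/2}\sum_{l\in A_{m,n}}q(l)\,t_n(l).\]

\begin{proposition}\label{gauss}
The element $w_{m,n}$ is a unitary commuting with $M_{\le m}$. Moreover:
\begin{itemize}
\item[(i)] if $y\in M_{>n}$ and $y_0$ is its part with degrees in $A_m\oplus A_{n,\infty}$ (where $A_0=0$), then $\|[w_{m,n},y]\|_2^2=2\|y-y_0\|_2^2$;
\item[(ii)] $w_{0,n}M_{\le n-1}w_{0,n}^*$ commutes with $N_{>n}$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $C=A_{m,n}$, $w=w_{m,n}$ and $t=t_n$. Since $\beta$ is non-degenerate on $C$,
\[w^*w=\frac1{|C|}\sum_{k,l\in C}\overline{q(l)}\,q(l+k)\,t(k)=\sum_{k\in C}q(k)\Big(\frac1{|C|}\sum_{l\in C}\beta(k,l)\Big)t(k)=1 .\]
Commutation with $M_{\le m}$ follows from \eqref{braid}.

(i) Let $y^k$ be the part of $y$ of degree $k\in A$. By \eqref{braid},
\[[w,y]=|C|^{-1/2}\sum_{k\in A}\sum_{l\in C}q(l)\,(1-\beta(k,l))\,t(l)y^k,\]
and the terms are orthogonal by \eqref{hilb}. The mean of $|1-\beta(k,l)|^2$ over $l\in C$ is $0$ for $k\in A_m\oplus A_{n,\infty}$, and it is $2$ for all other $k$.

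(ii) Now $m=0$. For $k\in A_n$ the identity $q(l)\beta(k,l)=\overline{q(k)}q(k+l)$ gives $\gamma_k(w)=\overline{q(k)}\,w\,t(-k)$. If $x\in M_{\le n-1}$, then by \eqref{braid}
\[\gamma_k(wxw^*)=w\,t(-k)\gamma_k(x)t(-k)^*w^*=wxw^* .\]
For $k\in A_{n,\infty}$ the automorphism $\gamma_k$ is trivial on $M_{\le n}$. So $wxw^*\in M_{\le n}$ is fixed by every $\gamma_k$, and \eqref{braid} shows that it commutes with $N_{>n}$.
\end{proof}

\section{Rieffel deformation and elementary equivalence}\label{comp}
In this section we compute $K_d(\cM)$. The first step uses only the Hilbert space structure \eqref{hilb}, which the deformation does not change.

\begin{proposition}\label{fact}
Let $m<n$ be indices and put $H=[1,m]$, $I=(m,n]$, $T=(n,\infty)$. Let $u\in\cM_{H\cup I}$ and $v\in\cM_{H\cup T}$ be unitaries with $v^*u\in\cM_{I\cup T}$. Then there is a unitary $h\in\cM_H$ such that $h^*u\in\cM_I$ and $h^*v\in\cM_T$.
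\end{proposition}
\begin{proof}
Represent $u$, $v$ and $y=v^*u$ by contractions $u_s,v_s,y_s$ in the respective subalgebras. By \eqref{hilb} we can expand
\[u_s=\sum U_s(f,g)\,e_fe_g,\qquad v_s=\sum V_s(f,r)\,e_fe_r,\qquad y_s=\sum Y_s(r,g)\,e_r^*e_g,\]
where $f,g,r\in\Lambda$ are supported in $H_s,I_s,T_s$ respectively. The matrices $U_s,V_s,Y_s$ have Hilbert--Schmidt norm at most $1$, and $\tau((e_fe_g)^*v_sy_s)=(V_sY_s)(f,g)$. Hence
\[|\tau(u_s^*v_sy_s)|=|\Tr(U_s^*V_sY_s)|\le\|U_s\|,\]
with the operator norm on the right. The left side tends to $1$. So there are $\xi_s\in M_{H_s}$ and $\eta_s\in M_{I_s}$ with $\|\xi_s\|_2=\|\eta_s\|_2=1$ and $\lim_\omega|\tau((\xi_s\eta_s)^*u_s)|=1$.

Put $h_s=E_{H_s}(u_s\eta_s^*)$. For $x,z\in M_{H_s}$ we have, again by \eqref{hilb},
\[|\tau(z^*h_sx)|=|\tau(z^*u_s\eta_s^*x)|\le\|z\|_2\|\eta_s^*x\|_2=\|z\|_2\|x\|_2 .\]
Thus $\|h_s\|\le1$. On the other hand $\|h_s\|_2\ge|\tau(\xi_s^*u_s\eta_s^*)|\to1$, so $h=(h_s)$ is a unitary of $\cM_H$. Next,
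\[\|E_{I_s}(h_s^*u_s)\|_2\ge|\tau(h_s^*u_s\eta_s^*)|=\|h_s\|_2^2\to1,\]
which means that $h^*u\in\cM_I$. Finally $h^*v=(h^*u)y^*$ lies in $\cM_{H\cup T}\cap\cM_{I\cup T}=\cM_T$.
\end{proof}

\begin{theorem}\label{values}
For every $d\in\NN$ we have
\[K_d(\cM)=\{\beta(k,k):k\in A,\ dk=0\}.\]
\end{theorem}
\begin{proof}
All commutants are taken in $\cM$. Let $dk=0$ and choose $i\in\NN$ with $k\in A_i$. Put $X_0=\{a_{\le i},b_{\le i},t_i(k)\}$. By \eqref{comm} we have $X_0'\subset\cM_{>i}$. By \eqref{braid} and the symmetry of $\beta$, the automorphism $\Ad t_i(k)^*$ agrees with $\gamma_k$ on $\cM_{>i}$. So $\gamma_k$ fixes $X_0'$ pointwise.

Given $X$, choose an index $m\ge i$ with $X\subset\cM_{\le m}$ and put $u=t_{m+1}(k)$. Given $Y\subset X_0'$, choose $n>m$ with $Y\subset\cM_{\le n}$ and put $v=t_{n+1}(k)$. Then $\Ad u=\gamma_k$ on $\cM_{\le m}$ and $\Ad v=\gamma_k$ on $\cM_{\le n}$, while $u^d=v^d=1$. This gives \eqref{rel} with $\kappa=\beta(k,k)$.

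Conversely, let $\kappa\in K_d(\cM)$, with $X_0$ as in Definition \ref{Kd}. Choose an index $m$ with $X_0\subset\cM_{\le m}$, and let $u$ be the unitary provided for
\[X=\{a_{\le m},\,b_{\le m},\,w_{0,m}\}.\]
Choose $n>m$ with $u\in\cM_{\le n}$, and put $I=(m,n]$ and
\[Y=\{a_I,\,b_I,\,w_{m,n}\}.\]
This set commutes with $\cM_{\le m}$, so $Y\subset X_0'$, and we get a unitary $v$ satisfying \eqref{rel}. By \eqref{comm} we have $v\in\cM_{I^c}$ and $v^*u\in\cM_{>m}$. Proposition \ref{fact} gives unitaries $h\in\cM_{\le m}$, $x\in\cM_I$ and $y\in\cM_{>n}$ with
\[u=hx,\qquad v=hy .\]

We now determine the degrees of $x$ and $y$. Represent them by contractions $x_s\in M_{I_s}$ and $y_s\in M_{>n_s}$. Since $y=h^*v$ commutes with $w_{m,n}$, Proposition \ref{gauss}(i) lets us assume that $y_s$ has degrees in $A_{m_s}\oplus A_{n_s,\infty}$. So we can write
\[x_s=\sum_{k\in A_{m_s}}x_s^k,\qquad y_s=\sum_{k\in A_{m_s}}y_s^k,\]
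where $x^k_s$ and $y^k_s$ are contractions with degrees in $k+A_{m_s,n_s}$ and in $k+A_{n_s,\infty}$ respectively. By \eqref{hilb} the products $(y_s^l)^*x_s^k$ are mutually orthogonal and have norms $\|y_s^l\|_2\|x_s^k\|_2$. Their degrees lie in $k-l+A_{m_s,\infty}$. The unitary $y^*x=v^*u$ commutes with $w_{0,m}$, so Proposition \ref{gauss}(i) yields
\[\lim_\omega\sum_k\|x_s^k\|_2^2\,\|y_s^k\|_2^2=1 .\]
Let $k_s$ maximize $\|x_s^k\|_2$. The above sum is at most $\|x_s^{k_s}\|_2^2$, and also at most $\|y_s^{k_s}\|_2^2+1-\|x_s^{k_s}\|_2^2$. Hence both $\|x_s^{k_s}\|_2$ and $\|y_s^{k_s}\|_2$ tend to $1$, that is, $x=(x_s^{k_s})$ and $y=(y_s^{k_s})$.

Let $\gamma$ be the automorphism $(\gamma_{k_s})_s$ of $\cM$. It preserves $\cM_{\le m}$. By \eqref{braid}, both $\Ad x$ and $\Ad y$ agree with $\gamma$ on $\cM_{\le m}$, and
\[yx=\gamma(x)y=\lim_\omega\beta(k_s,k_s)\,xy .\]
Since $vu=h\gamma(h)yx$ and $uv=h\gamma(h)xy$, we obtain $\kappa=\lim_\omega\beta(k_s,k_s)$.

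Finally, $u^d=h_dx^d$ and $v^d=h_dy^d$, where $h_d=h\gamma(h)\cdots\gamma^{d-1}(h)$. Thus $x^d=y^d\in\cM_I\cap\cM_{>n}=\CC$, so $|\tau(x^d)|=1$. But $(x_s^{k_s})^d$ has degrees in $dk_s+A_{m_s,n_s}$, and its trace vanishes unless $dk_s=0$. Hence $dk_s=0$ for $\omega$-almost all $s$. Only finitely many $k\in A$ satisfy $dk=0$, so $k_s$ is almost everywhere equal to one of them.
\end{proof}

\begin{theorem}\label{main}
If $\eps\neq\delta$, then $M_\eps\not\equiv M_\delta$. In particular $M_\eps\not\equiv M_\eps^\op$ for every $\eps$.
\end{theorem}
\begin{proof}
By Theorem \ref{values},
\[K_{p_j}(M_\eps^\omega)=\{\exp(2\pi i\,\eps_jr^2/p_j):r\in\ZZ\}.\]
As $-1$ is not a square modulo $p_j$, this set contains $\exp(2\pi i/p_j)$ if and only if $\eps_j=1$. So the sets $K_d(M_\eps^\omega)$ determine $\eps$. The last statement follows from \eqref{opp}.
\end{proof}

\begin{remark}\label{conseq}
Ultrapowers commute with passing to the opposite algebra. If $M_\eps\equiv P$ and $P\cong P^\op$, we would get $M_\eps^\op\equiv P^\op\equiv M_\eps$. Hence no factor elementarily equivalent to $M_\eps$ is anti-isomorphic to itself. This excludes group factors, group measure space factors, their ultraproducts, and matrix ultraproducts. A McDuff factor is isomorphic to all its amplifications, so $M_\eps$ is not equivalent to any amplification of $M_\eps^\op$ either.
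\end{remark}

\section{On a family of full factors}\label{full}
The proof of Theorem \ref{values} depends on central sequences, and $N$ has only trivial ones. We shall show that $\cN$ nevertheless determines the finite subsets of $\cM$ up to unitary conjugacy, which is enough to recover $K_d(\cM)$. In this section commutants are taken in $\cN$.

\begin{definition}
A homomorphism $\pi$ from $G$ to the unitary group of $\cN$ is \emph{admissible} if there is a finite set $Y\subset\pi(G)'$ with $(\pi(G)\cup Y)'=\CC$.
\end{definition}

We shall use a deformation of the type introduced in \cite{IPP}. Suppose that $L(\FF_4)$ is generated by free Haar unitaries $x_1,\dots,x_4$, and write $x_j=\exp(ic)$ with $c=c^*\in W^*(x_j)$. Multiplying one $x_l$, $l\ne j$, on either side by $\exp(itc)$, $t\in\mathbb R$, we again get a generating family of free Haar unitaries. So the moves
\[(a,\tilde a)\to(a\tilde a,\tilde a)\to(a\tilde a,a^{-1})\to(\tilde a,a^{-1}),\]
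and the same moves for $(b,\tilde b)$, can be made along continuous paths of such families. This gives a pointwise $\|\cdot\|_2$-continuous path $(\alpha_t)_{0\le t\le1}$ of automorphisms of $L(\FF_4)$ with $\alpha_0=\id$, $\alpha_1(a)=\tilde a$ and $\alpha_1(b)=\tilde b$.

The unitaries $a_{>n}$, $b_{>n}$, $\tilde a_{\{n+1\}}$, $\tilde b_{\{n+1\}}$ commute with $M_{\le n}$. They generate a copy of $\FF_4$, as one sees from the coordinate $n+1$. Together with $M_{\le n}$ they therefore generate a subalgebra
\[D_n=M_{\le n}\vt L(\FF_4)\subset N.\]
The subalgebras $D_n^0=M_{\le n}\vt L(\FF_2)$, generated by $M_{\le n}$, $a_{>n}$ and $b_{>n}$, increase with $n$ and generate $N$. The automorphisms $\alpha^n_t=\id\otimes\alpha_t$ of $D_n$ fix $M_{\le n}$ pointwise, and
\begin{equation}\label{push}
\alpha_1^n(D_n^0)\subset M_{\le n+1}.
\end{equation}
For an index $n$, the corresponding ultraproducts are denoted by $\cD_n$ and $\cD_n^0$.

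\begin{proposition}\label{small}
The inclusion $\cM\subset\cN$ has the following properties.
\begin{itemize}
\item[(i)] Every finite subset of $\cM$ is contained in $\pi(G)''$ for some admissible $\pi$.
\item[(ii)] If $\pi$ is admissible, then $z\pi(G)''z^*\subset\cM$ for some unitary $z\in\cN$.
\item[(iii)] If $Z\subset\cM$ is finite and $zZz^*\subset\cM$ for a unitary $z\in\cN$, then $\Ad z$ agrees on $Z$ with $\Ad z_0$ for some unitary $z_0\in\cM$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Choose an index $n$ such that the set lies in $\cM_{\le n-1}$, and let $\pi_0(g)=g_{\le n}$. By \eqref{comm} we have $\pi_0(G)'=\cN_{>n}$, and $\pi_0$ is admissible with $Y=\{a_{>n},b_{>n}\}$. By Proposition \ref{gauss}(ii), $w_{0,n}\cM_{\le n-1}w_{0,n}^*\subset\pi_0(G)''$. So we can take $\pi=\Ad w_{0,n}^*\circ\pi_0$.

(ii) By property (T) there are a finite generating set $F\subset G$ and $c_0>0$ with the following property. Every unitary representation of $G$ which has a unit vector moved by less than $c_0$ by each $g\in F$ has a non-zero invariant vector. Let $Y$ be as in the definition of admissibility, and choose $n$ with $\pi(F)\cup Y\subset\cD^0_n$. The center of $\pi(G)'\cap\cD_n$ commutes with $\pi(G)\cup Y$, so $\pi(G)'\cap\cD_n$ is a factor. Represent $\pi(g)$, $g\in F$, by contractions $x_{g,s}\in D^0_{n_s}$ and put
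\[f_s(t)=\inf_z\,\max_{g\in F}\|zx_{g,s}z^*-\alpha_t^{n_s}(x_{g,s})\|_2,\]
where $z$ runs over the unitaries of $D_{n_s}$. Each $f_s$ is continuous and $f_s(0)=0$.

Let $(t_s)$ be any family in $[0,1]$ with $\lim_\omega f_s(t_s)<c_0$. Let $\rho$ be the composition of $\pi$ with the automorphism $(\alpha^{n_s}_{t_s})_s$ of $\cD_n$. We claim that $\rho$ and $\pi$ are unitarily conjugate in $\cD_n$, so that $\lim_\omega f_s(t_s)=0$ (compare \cite{Br}).

By the choice of $c_0$, the representation $\xi\mapsto\rho(g)\xi\pi(g)^*$ on $L^2(\cD_n)$ has a non-zero invariant vector. Its polar part is a partial isometry $y\neq0$ in $\cD_n$ with $\rho(g)y=y\pi(g)$. The projections $y^*y$ and $yy^*$ belong to $\pi(G)'\cap\cD_n$ and $\rho(G)'\cap\cD_n$ respectively, and both algebras are finite factors. Multiplying $y$ on the right by a projection of the first, we may assume that $\tau(y^*y)=1/r$ with $r\in\NN$. Choose unital systems of $r\times r$ matrix units $(e_{ij})$ and $(e'_{ij})$ in the two factors, with $e_{11}=y^*y$ and $e'_{11}=yy^*$. Then $\sum_ie'_{i1}ye_{1i}$ is a unitary which conjugates $\pi$ to $\rho$. This proves the claim.

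Suppose that $\lim_\omega f_s(1)\ge c_0$. By continuity there are $t_s$ with $f_s(t_s)=c_0/2$ for almost all $s$, which contradicts the claim. So the claim applies to $t_s=1$, and by \eqref{push} there is a unitary $z$ with $z\pi(G)z^*\subset\cM_{\le n+1}$. By \eqref{comm} the algebra $\cM_{\le n+1}=\{a_{>n+1},b_{>n+1}\}'$ is a commutant. Hence it contains $z\pi(G)''z^*$ as well.

(iii) Choose $n$ with $Z\cup zZz^*\subset\cM_{\le n}$ and $z\in\cD_n^0$, and put $z_0=\alpha_1^n(z)$. Then $z_0\in\cM$ by \eqref{push}. For $x\in Z$ we have $z_0xz_0^*=\alpha_1^n(zxz^*)=zxz^*$.
\end{proof}

\begin{theorem}\label{mainfull}
If $\eps\ne\delta$, then $N_\eps\not\equiv N_\delta$. In particular the full factor $N_\eps$ is not elementarily equivalent to $N_\eps^\op$, nor to any factor anti-isomorphic to itself.
\end{theorem}
\begin{proof}
Let $\cM\subset\cN$ be the ultrapowers belonging to $\eps$ and $\omega$, and let $\cM^\circ\subset\cN^\circ$ be those belonging to $\delta$ and $\omega'$. Assume that $\cN\cong\cN^\circ$.

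Let $\Phi:\cN\to\cN^\circ$ be an isomorphism, and let $Z\subset Z_1\subset\cM$ be finite sets with $\Phi(Z)\subset\cM^\circ$. We first note that $\Phi$ can be modified, without changing it on $Z$, so that $\Phi(Z_1)\subset\cM^\circ$. Isomorphisms preserve admissibility, so parts (i) and (ii) of Proposition \ref{small} give a unitary $z\in\cN^\circ$ with $z\Phi(Z_1)z^*\subset\cM^\circ$. Part (iii), applied to $\Phi(Z)$, gives $z_0\in\cM^\circ$. Then $\Ad(z_0^*z)\circ\Phi$ is the required isomorphism. The same holds for $\Phi^{-1}$.

Now let $\kappa\in K_d(\cM)$, with $X_0$ as in Definition \ref{Kd}. We modify $\Phi$ five times, always keeping its values on the elements chosen earlier.
\begin{itemize}
\item Arrange that $X_0^\circ=\Phi(X_0)\subset\cM^\circ$.
\item Given a finite $X^\circ\subset\cM^\circ$, arrange that $X=\Phi^{-1}(X^\circ)\subset\cM$.
\item Take the unitary $u\in\cM$ provided for $X$, and arrange that $u^\circ=\Phi(u)\in\cM^\circ$.
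\item Given a finite $Y^\circ\subset(X_0^\circ)'\cap\cM^\circ$, arrange that $Y=\Phi^{-1}(Y^\circ)\subset\cM$. Then $Y\subset X_0'$.
\item Take the unitary $v\in\cM$ provided for $Y$, and arrange that $v^\circ=\Phi(v)\in\cM^\circ$.
\end{itemize}
The last isomorphism carries \eqref{rel} to the same relations for $X^\circ,Y^\circ,u^\circ,v^\circ$. So $\kappa\in K_d(\cM^\circ)$. By symmetry $K_d(\cM)=K_d(\cM^\circ)$ for all $d$, and the proof of Theorem \ref{main} gives $\eps=\delta$. The remaining statements follow from \eqref{opp} and the argument of Remark \ref{conseq}.
\end{proof}

\section{On a family of simple $\C^*$-algebras}
Elementary equivalence of $\C^*$-algebras means isomorphism of some norm ultrapowers. We pass from factors to $\C^*$-algebras in the same way as in \cite{BCI}.

Let $B_\eps\subset M_\eps$ be the $\C^*$-algebra generated by the $e_g$, $g\in\Lambda$. It is the Rieffel deformation of $\C^*_r(\Lambda)$, that is, a reduced twisted group $\C^*$-algebra. The algebras $\C^*_r(G_i)$ are simple by \cite{PS}, and they are exact because the groups $G_i$ are hyperbolic. So their infinite tensor product $\C^*_r(\Lambda)$ is simple and exact. By \cite{BK}, every reduced twisted group $\C^*$-algebra of a $\C^*$-simple group is simple and has a unique tracial state, and this applies to $B_\eps$. The map of Remark \ref{emb} embeds $B_\eps$ in the tensor product of $\C_r^*(\Lambda)$ with an AF algebra, so $B_\eps$ is exact. We put $C_\eps=B_\eps\otimes\cZ$, where $\cZ$ is the Jiang--Su algebra.

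\begin{theorem}
The $\C^*$-algebras $C_\eps$ are unital, separable, simple, exact and $\cZ$-stable, and each has a unique tracial state. No two of them are elementarily equivalent, and $C_\eps^\op\cong C_{-\eps}$. In particular $C_\eps$ is not elementarily equivalent to $C_\eps^\op$.
\end{theorem}
\begin{proof}
The listed properties follow from those of $B_\eps$ and $\cZ$. The proof of \eqref{opp}, together with $\cZ^\op\cong\cZ$, gives $C_\eps^\op\cong C_{-\eps}$.

We use the following theorem of N.~Ozawa \cite{Oz}. In an exact $\cZ$-stable $\C^*$-algebra, a contraction annihilated by all tracial states lies within any given $r>0$ of a sum of commutators, where the number of commutators and the norms of their entries are bounded in terms of $r$ alone. Applied to the entries of $x-\tau(x)1$, it shows that every norm ultrapower of $C_\eps$ has a unique tracial state $\tau$.

The weak closure of $C_\eps$ in its tracial representation is $M_\eps\vt R\cong M_\eps$. By the Kaplansky density theorem, the quotient of the norm ultrapower by the ideal $\{x:\tau(x^*x)=0\}$ is therefore $M_\eps^\omega$. An isomorphism between norm ultrapowers of $C_\eps$ and $C_\delta$ preserves this ideal, so it gives $M_\eps\equiv M_\delta$. By Theorem \ref{main} we conclude that $\eps=\delta$.
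\end{proof}

\end{document}
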